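# Limit profiles for the ASEP with two open boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** He and Schmid found the total-variation limit profile of the asymmetric simple exclusion process (ASEP) with one open boundary, assuming that the entry rate exceeds the exit rate. We determine the limit profile for two open boundaries with arbitrary rates, throughout the high and low density phases. The profile is Gaussian with an explicit window of order $\sqrt N$, except in one degenerate regime where it is Tracy–Widom. In particular we prove the cutoff conjecture of Gantert, Nestoridi and Schmid.

## 1. Results

Fix $q\in[0,1)$ and $\alpha,\beta,\gamma,\delta\ge0$. In the open ASEP on $\{1,\dots,N\}$, particles jump right at rate $1$ and left at rate $q$, subject to exclusion. They enter and exit at site $1$ at rates $\alpha$ and $\gamma$, and they exit and enter at site $N$ at rates $\beta$ and $\delta$. If $\alpha+\beta>0$ there is a unique stationary law $\mu_N$, and we set
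$$d_N(t)=\max_\eta\|\mathbb P_\eta(\eta_t\in\cdot)-\mu_N\|_{\rm TV}.$$
Put
$$\kappa_+(x,y)=\frac{1-q-x+y+\sqrt{(1-q-x+y)^2+4xy}}{2x},\qquad \kappa_+(0,y)=\infty,$$
$$a=\kappa_+(\alpha,\gamma),\quad b=\kappa_+(\beta,\delta),\qquad \theta_L=\Big(\frac{a-1}{a+1}\Big)_+,\quad \theta_R=\Big(\frac{b-1}{b+1}\Big)_+ ,$$
where the fractions equal $1$ at infinity. The *high density phase* is $\theta_R>\theta_L$, that is, $b>\max(a,1)$. The *low density phase* is $\theta_L>\theta_R$. The model with one open boundary is the case $\beta=\delta=0$, for which $\theta_R=1$.

### Previous results

- He and Schmid [HS], building on Bufetov and Nejjar [BN], found the limit profile for $\beta=\delta=0$ and $\alpha>\gamma>0$. That chain is reversible, and their proof uses a Hecke algebra.
- Gantert, Nestoridi and Schmid [GNS] proved cutoff when exactly one of $\alpha,\beta$ vanishes. For $\alpha,\beta>0$ in the high and low density phases, they proved that the mixing time has order $N$ and conjectured cutoff [GNS, Conjecture 1.8].
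- Elboim and Schmid [ES] proved this conjecture in the totally asymmetric case $q=\gamma=\delta=0$, using last passage percolation. Their theorem gives neither the window nor the profile.
- Ferrari and Schmid [FS] estimated mixing times near the triple point $a=b=1$.

To my knowledge, cutoff has remained open for $q,\alpha,\beta>0$, and no limit profile was known for $\alpha,\beta>0$, even when $q=0$.

### New results

For $\theta_R>\theta_L$ define
$$\tau_*=\frac{4\theta_R}{\theta_R^2-\theta_L^2},\qquad V=\theta_L(1-\theta_L^2)\,\tau_*+\theta_R(1-\theta_R^2)\Big(\tau_*-\frac2{\theta_R}\Big),\qquad \omega=\frac{2\sqrt V}{\theta_R^2-\theta_L^2}.$$
Since $\tau_*\ge4/\theta_R$, we have $V>0$ unless $(\theta_L,\theta_R)=(0,1)$. Let $\Phi$ be the standard normal distribution function.

**Theorem 1.** *Let $q\in[0,1)$ and $\alpha,\beta,\gamma,\delta\ge0$ satisfy $\theta_R>\theta_L$, and let $c\in\mathbb R$.*

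*(a) If $(\theta_L,\theta_R)\ne(0,1)$, then*
$$\lim_{N\to\infty}d_N\Big(\frac{\tau_*N+c\,\omega\sqrt N}{1-q}\Big)=1-\Phi(c).$$

*(b) If $(\theta_L,\theta_R)=(0,1)$, that is, $a\le1$ and $\beta=0$, then*
$$\lim_{N\to\infty}d_N\Big(\frac{4N+2^{4/3}c\,N^{1/3}}{1-q}\Big)=\begin{cases}1-F_{\rm GSE}(c),&a<1,\\ 1-F_{\rm GOE}(c),&a=1.\end{cases}$$

The map $\eta(x)\mapsto1-\eta(N+1-x)$ exchanges $(\alpha,\gamma)$ with $(\beta,\delta)$, so the theorem also covers the low density phase. With $\hat a=\max(a,1)$ and $b<\infty$,
$$\tau_*=\frac{(b^2-1)(\hat a+1)^2}{(b-\hat a)(\hat ab-1)},$$
which is the constant conjectured in [GNS]. We do not treat $\theta_L=\theta_R$. For $\alpha,\beta>0$ this is the coexistence line together with the maximal current phase, where no cutoff is expected [ES].

The case $\beta=\delta=0$ gives the theorem of [HS] without the assumption $\alpha>\gamma$. With $\rho=1/(1+a)$, the window constants there are $2^{4/3}$ and $\sqrt{1-2\rho}/(\rho(1-\rho))$. They differ from the constants printed in the arXiv version of [HS], but they are what one gets by inverting the current theorem quoted there.

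Let $\mathcal J_t$ be the number of particles at time $t/(1-q)$ in the ASEP on $\{1,2,\dots\}$ with boundary rates $\alpha,\gamma$, started empty. He [He] proved the following for $\alpha>\gamma$ and expected that restriction to be unnecessary.

**Theorem 2.** *If $\alpha>0$ and $\rho=1/(1+a)<1/2$, then $t^{-1/2}(\mathcal J_t-\rho(1-\rho)t)$ converges in law to a centred normal variable of variance $\rho(1-\rho)(1-2\rho)$.*

### Quoted results

Apart from standard facts, we use two published theorems.

**Theorem A** ([ACG, Appendix B, (B.1)–(B.2)]; see also Proposition 3.4 there). *Run the ASEP on $\mathbb Z$ with exactly the sites $x\le0$ initially occupied. Let $\mathcal N_\tau(x)$ count the particles to the right of $x$ at time $\tau/(1-q)$. For each $\kappa<1$ there is $c_0>0$ such that for $\tau>1$, $|x|\le\kappa\tau$ and $s\ge0$,*
$$\mathbb P\Big(\Big|\mathcal N_\tau(x)-\frac{(\tau-x)^2}{4\tau}\Big|\ge s\tau^{1/3}\Big)\le c_0^{-1}e^{-c_0s}.$$

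**Theorem B** ([He, Theorem 1.1]). *As $t\to\infty$, the probability $\mathbb P(\mathcal J_t\ge t/4-2^{-4/3}t^{1/3}s)$ tends to $F_{\rm GSE}(s)$ if $a<1$ and to $F_{\rm GOE}(s)$ if $a=1$.*

Theorem B fixes our normalization of the Tracy–Widom laws. It is used only for Theorem 1(b).

### Idea of the proof

We show that the chain has mixed once the right boundary has noticeably reduced the current through the left boundary (Proposition 4). That current is approximately the smaller of two costs. One belongs to a space-time path that stays on the left boundary. The other belongs to a path that crosses the segment, follows the right boundary, and returns. The two costs are asymptotically independent and Gaussian.

For $q=\gamma=\delta=0$ these paths are the last passage geodesics of [ES]. For $q>0$ there is no last passage representation. We replace it by a path decomposition at the boundary with polylogarithmic error (Proposition 5).

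Three ideas are borrowed. Lemma 3 adapts the label argument of Balázs and Seppäläinen [BS]. Flushing out discrepancies with second class particles injected at a boundary comes from [GNS]. Reading current fluctuations off Bernoulli data along a characteristic goes back to Ferrari and Fontes [FF].

## 2. Height functions

From now on all rates are multiplied by $p=1/(1-q)$, and $\bar d(t)=d_N(t/(1-q))$. We assume $\theta_R>\theta_L$, so $\alpha>0$.

A *height function* on an interval $I\subset\mathbb Z$ is a map $f:I\to\mathbb Z$ with increments $\pm1$. It encodes a configuration through $f(x)-f(x-1)=1-2\eta(x)$. An *up-move* at $x$ replaces $f(x)$ by $\min_yf(y)+1$, and a *down-move* replaces it by $\max_yf(y)-1$. Here $y$ runs over the neighbours of $x$ in $I$.

Each $x\in\mathbb Z$ carries independent Poisson *bulk clocks*: an up-clock of rate $p$ and a down-clock of rate $pq$. There are also independent *boundary clocks*, with up and down rates $p\alpha,p\gamma$ at $0$ and $p\beta,p\delta$ at $N$. A *system* assigns one of three types to each of the two boundaries $z\in\{0,N\}$:

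- *absent*: the interval continues to infinity beyond $z$, and $z$ uses its bulk clocks;
- *open*: the interval ends at $z$, and $z$ uses its boundary clocks;
- *fast*: the interval ends at $z$, and $z$ uses both of its up-clocks and no down-clock.

All other points use their bulk clocks. We name six systems.

| system | $\mathbb Z$ | $\mathsf L$ | $\mathsf R$ | $\mathsf{LR}$ | $\mathsf F$ | $\mathsf{LF}$ |
|---|---|---|---|---|---|---|
| type at $0$ | absent | open | absent | open | fast | open |
| type at $N$ | absent | absent | open | open | absent | fast |

An *$S$-solution* is a height function evolving by the moves of system $S$. We write $g(v)=g_t(y)$ for $v=(y,t)$. For $u=(x,s)$ with $s\le t$, let $D^S(u;v)$ be the value at $v$ of the $S$-solution started at time $s$ from the wedge $|\cdot-x|$. Put
$$D=D^{\mathsf{LR}},\qquad o=(0,0),\qquad h=D(o;\cdot).$$
Thus $h$ is the height function of the open ASEP started empty, and $D^{\mathsf L}(o;(0,t))=2\mathcal J_t$. The reflection $x\mapsto N-x$ exchanges the two boundaries, so statements about one boundary have mirror versions.

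### Monotonicity

Moves preserve the pointwise order of height functions and the sitewise order of configurations. Since $g_s\le g_s(x)+|\cdot-x|$, every $S$-solution satisfies
$$g(v)\le g(u)+D^S(u;v).\tag{1}$$
In particular $D^S$ obeys the triangle inequality.

A fast endpoint never moves down. Whenever either up-clock rings there, it takes the largest value allowed by its inner neighbour. So making a boundary fast can only increase heights, and on the common domains
$$D^{\mathsf F}\ge\max(D^{\mathbb Z},D^{\mathsf L}),\qquad D^{\mathsf{LF}}\ge D^{\mathsf L}.\tag{2}$$
Solutions are 1-Lipschitz, and a wedge remains unchanged far from its tip. Hence
$$D^{\mathbb Z}((x,s);(y,t))\ge|y-x|,\qquad D^{\mathsf L}((0,s);(y,t))\ge y.\tag{3}$$

### Conventions

Let $T=\lceil2\tau_*N\rceil$ and $K=\lceil\log^2N\rceil$. Unless stated otherwise, times are integers in $[0,T]$ and positions are integers in $[-N^2,N^2]$.

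An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$, uniformly in the points involved. We may therefore intersect such events over all choices of points. We write $o_P(\sqrt N)$ for a variable which, divided by $\sqrt N$, tends to $0$ in probability.

Poisson tail bounds give the following w.o.p.

**(P1)** At most $K$ rings occur at any position in any time interval $(s,s+1]$.

**(P2)** For a small constant $\epsilon_0>0$ and $t-s\le\epsilon_0N$, the value of a solution at $(y,t)$ is determined by its time-$s$ values and the later rings within distance $N/4$ of $y$. Indeed, influence from farther away needs a time-ordered chain of rings at $\lfloor N/4\rfloor$ consecutive positions. In particular, for such times $D(u;v)=D^{\mathsf L}(u;v)$ if $y\le N/2$, and $D(u;v)=D^{\mathsf R}(u;v)$ if $y\ge N/2$.

### Bulk estimates

Put $j(\vartheta)=(1-\vartheta^2)/2$ and $\ell(x,\tau)=(\tau^2+x^2)/(2\tau)$, with $\ell(0,0)=0$. Then
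$$\ell(x,\tau)=\vartheta x+j(\vartheta)\tau+\frac{(x-\vartheta\tau)^2}{2\tau}.\tag{4}$$
For fixed $\kappa<1$, w.o.p.,
$$D^{\mathbb Z}(u;u+(x,\tau))\le\ell(x,\tau)+K\tau^{1/3}\qquad(\tau>1,\ |x|\le\kappa\tau),\tag{5}$$
$$D^{\mathbb Z}(u;u+(x,\tau))\ge\vartheta x+j(\vartheta)\tau-K\tau^{1/3}\qquad(\text{all }x,\tau\text{ and }|\vartheta|\le\kappa).\tag{6}$$
To see this, note that $D^{\mathbb Z}(o;(x,\tau))=x+2\mathcal N_\tau(x)$. Theorem A and (4) give (5), and they give (6) when $\tau>1$ and $|x|\le(1+\kappa)\tau/2$. The remaining cases of (6) follow from (3) and the identity
$$|x|-|\vartheta x|-j(\vartheta)\tau=(1-|\vartheta|)\big(|x|-\tfrac12(1+|\vartheta|)\tau\big).$$

## 3. A mixing criterion and a path decomposition

Consider evolving configurations $\xi\le\zeta'$ with the same left boundary type. A *discrepancy* is a site where they differ. Assume there are none far to the left. Let $n_t(y)$ be the number of discrepancies at sites $\le y$ at time $t$, plus the number destroyed so far at the left boundary. For the associated height functions,
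$$h^\xi_t(y)-h^{\zeta'}_t(y)-2n_t(y)\quad\text{does not depend on }(y,t).\tag{7}$$
Indeed, the height difference increases by $2$ across each discrepancy. At a left endpoint it increases by $2$ exactly when a discrepancy is destroyed there. If there is no left endpoint, it is constant far to the left.

**Lemma 3.** *Let $\xi\le\zeta\le\zeta'$, where $\zeta,\zeta'$ follow a system $S$, and $\xi$ follows either $S$ or $S$ with its open right boundary made fast. Suppose that initially $\zeta$ and $\zeta'$ differ at exactly one site, which is the leftmost discrepancy of $(\xi,\zeta')$. Let $\chi_t$ be the site where $\zeta_t\ne\zeta'_t$. Set $\chi_t=-\infty$ or $+\infty$ once this difference has been destroyed at the left or right boundary, respectively. Then for all real $t\ge0$ and integers $k\ge1$,*
$$\mathbb P(y<\chi_t<\infty,\ n_t(y)\ge k)\le q^k.$$
*If $\xi$ follows $S$, then also $\mathbb P(\chi_t>y,\ n_t(y)\ge k)\le q^k$.*

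*Proof.* The order persists, since making the right boundary fast adds exits and suppresses entries.

Rank the discrepancies of $(\xi,\zeta')$ as $1,2,\dots$ from the left, letting those destroyed at the left boundary keep their ranks. The right boundary can create or delete only a discrepancy of the highest rank. Call $\{i,i+1\}$ *active* when the discrepancies of these ranks occupy adjacent sites $x,x+1$.

Define a walk $\iota_t$ on $\{1,2,\dots\}$ started at $1$. While $\{i,i+1\}$ is active, an up-ring at $x$ sends $i+1$ to $i$, and a down-ring at $x$ sends $i$ to $i+1$. In $\zeta$, the site $\chi_t$ is vacant and all other discrepancy sites are occupied. So $\chi_t$ has rank $\iota_t$ as long as it is finite.

A ring between two discrepancies changes neither $\xi$ nor $\zeta'$. Without changing the law of the three processes, we may therefore use an independent second copy of the clocks at $x$ whenever $x$ and $x+1$ are both discrepancies. Then $(\xi,\zeta')$ depends only on the first copy.

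Given $(\xi,\zeta')$, the walk is a time-inhomogeneous birth and death chain. Each edge is either inactive or has rate $pq$ upwards and $p$ downwards. The law $\pi(i)=(1-q)q^{i-1}$ is reversible for every such generator. By monotonicity, $\iota_t$ is dominated by the chain started from $\pi$. Thus $\mathbb P(\iota_t>k)\le q^k$.

If $y<\chi_t<\infty$, then $\iota_t>n_t(y)$, which proves the first claim. Suppose $\xi$ follows $S$ and $\chi$ is destroyed at the right boundary with rank $i$. No discrepancies are created, so only ranks below $i$ remain. Hence $\iota_t=i>n_t(y)$ from then on, which proves the second claim. ∎

**Proposition 4 (mixing criterion).** *For $N\ge2$, real $t\ge0$ and integers $k\ge1$,*
$$\bar d(t)\le\mathbb P\big(D^{\mathsf L}(o;(0,t))-h_t(0)<2k\big)+Nq^k .$$

*Proof.* Let $\xi$ follow $\mathsf{LF}$ from the empty configuration. For $0\le i\le N$, let $\zeta^i$ follow $\mathsf{LR}$ with exactly the rightmost $i$ sites initially occupied. By monotonicity, $\bar d(t)\le\mathbb P(\zeta^0_t\ne\zeta^N_t)$.

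Let $n^i$ count the discrepancies of $(\xi,\zeta^i)$ destroyed at the left boundary by time $t$. Every discrepancy of $(\xi,\zeta^0)$ is one of $(\xi,\zeta^i)$, so $n^i\ge n^0$. Lemma 3 for $\xi\le\zeta^{i-1}\le\zeta^i$ with $y=0$ gives
$$\mathbb P(\zeta_t^{i-1}\ne\zeta_t^i,\ n^0\ge k)\le q^k.$$
By (7) and (2),
$$2n^0=D^{\mathsf{LF}}(o;(0,t))-h_t(0)\ge D^{\mathsf L}(o;(0,t))-h_t(0).$$
Summing over $i$ finishes the proof. ∎

Now let $S,S'$ be systems that differ only in the type of one boundary $z$. Let $I$ be the intersection of their intervals, so that $z$ is an endpoint of $I$. For a height function $\phi$ defined on $I$ or a larger interval, let $\bar\phi$ be the height function for $S$ that equals $\phi$ on $I$ and equals $\phi(z)+|\cdot-z|$ off $I$. This operation maps a wedge with tip in $I$ to the same wedge.

**Proposition 5 (path decomposition).** *Let $g$ be an $S'$-solution started at time $s$ from data independent of the clocks. Let $f$ be the $S$-solution started at time $s$ from $\bar g_s$. Let $v=(y,t)$ with $y\in I$ and $t\ge s$. Then w.o.p. either $f(v)=g(v)$ or*
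$$\min\{f(v),g(v)\}\ \ge\ \min_{s\le r\le t}\big[g_r(z)+D^S((z,r);v)\big]-6K.\tag{8}$$
*If $y=z$, or if $g_s=|\cdot-z|$, then (8) also holds when $f(v)=g(v)$.*

*Proof.* The last sentence follows by taking $r=t$ or $r=s$, respectively. For the main claim, assume by reflection that $z=0$.

For real $r\in[s,t]$, let $\Lambda(r)$ be the value at $v$ of the $S$-solution started at time $r$ from $\bar g_r$. Then $\Lambda(s)=f(v)$ and $\Lambda(t)=g(v)$.

Between rings at $0$, the process $\bar g_r$ is itself an $S$-solution. Indeed, the two systems make the same moves on $I\setminus\{0\}$, and moves off $I$ have no effect because $\bar g_r$ is linear there. So $\Lambda$ can jump only when a clock at $0$ rings.

Let $r$ be such a ring time. Let $\phi^-\le\phi^+$ be the two height functions on $I$ that agree with $g_r$ off $0$. Let $f^-$, $f^+$ and $w$ be the $S$-solutions started at time $r$ from $\bar\phi^-$, $\bar\phi^+$ and $\phi^-(0)+|\cdot|$.

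Both $\bar g_r$ and the result of applying the $S$-move at time $r$ (if any) to $\bar g_{r-}$ lie between $\bar\phi^-$ and $\bar\phi^+$. Hence
$$f^-(v)\le\Lambda(r-),\ \Lambda(r)\le f^+(v).$$

The configurations of $w,f^-,f^+$ satisfy the hypotheses of Lemma 3, with $\chi$ starting at site $1$. Applying (7) to the pairs $(f^-,f^+)$ and $(w,f^+)$ gives
$$f^+(v)-f^-(v)=2\cdot\mathbf 1\{\chi_t>y\},\qquad w(v)-f^+(v)=2n_t(y)-2.$$
By Lemma 3 and the strong Markov property, the expected number of ring times at $0$ for which $\chi_t>y$ and $n_t(y)\ge K$ is $O(Tq^K)$. So w.o.p., at every jump time $r$ of $\Lambda$,
$$\min\{\Lambda(r-),\Lambda(r)\}\ge f^-(v)\ge w(v)-2(K-1)\ge g_r(0)+D^S((0,r);v)-2K.$$
By (P1) and the triangle inequality, replacing $r$ by $\lfloor r\rfloor$ on the right costs at most $4K$.

If $f(v)\neq g(v)$, then $\Lambda$ has a jump. Its first jump has $\Lambda(r-)=f(v)$, and its last jump has $\Lambda(r)=g(v)$. This proves (8). ∎

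## 4. The half-line

We first show that a boundary cannot increase the current appreciably.

**Lemma 6.** *Fix $\kappa<1$. W.o.p., for all $u=(x,s)$ and $v=(y,t)$ with $s\le t$, $0\le x,y\le T$ and $|y-x|\le\kappa(t-s)$,*
$$D^{\mathsf F}(u;v)\le\ell(y-x,t-s)+N^{0.45}.$$

*Proof.* Let $\tau=t-s$. If $\tau<2N^{0.4}$, then (P1) gives $D^{\mathsf F}(u;v)\le(1+2K)\tau$, which suffices.

Otherwise we bend the segment from $u$ to $v$ away from the boundary. Choose $k\ge1$ with $N^{0.4}\le2^{-k}\tau<2N^{0.4}$. List the times $s$, $t$, $\lfloor s+2^{-i}\tau\rfloor$ and $\lfloor t-2^{-i}\tau\rfloor$, for $1\le i\le k$, as $r_0<\dots<r_{2k}$. With $w=(y-x)/\tau$, set
$$x_i=\big\lceil x+w(r_i-s)+\min(r_i-s,t-r_i)^{0.7}\big\rceil,\qquad u_i=(x_i,r_i),\qquad\tau_i=r_{i+1}-r_i.$$
Then $\tau_i\ge N^{0.4}/2$ and $x_{i+1}-x_i=w\tau_i+e_i$, where $e_i=O(\tau_i^{0.7})$ and $\sum_ie_i=0$. Writing $\ell_i=\ell(u_{i+1}-u_i)$, we get
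$$\sum_i\ell_i=\ell(y-x,\tau)+\sum_i\frac{e_i^2}{2\tau_i}\le\ell(y-x,\tau)+O(N^{0.4}\log N).\tag{9}$$
For the first and last piece, (P1) gives $D^{\mathsf F}(u_i;u_{i+1})=O(KN^{0.4})$.

For any other piece we have $x_i,x_{i+1}\ge\tau_i^{0.7}/2$. Let $w_i=w+e_i/\tau_i$ and $\epsilon=\tau_i^{-0.3}$. For $r\in[r_i,r_{i+1}]$, put $\bar x=x_i+w_i(r-r_i)$, so that $\bar x\ge\tau_i^{0.7}/2$. Apply (6), with a slightly larger $\kappa$, using $\vartheta=w_i-\epsilon$ for the first term below and $\vartheta=w_i+\epsilon$ for the second:
$$\begin{aligned}D^{\mathbb Z}(u_i;(0,r))+D^{\mathbb Z}((0,r);u_{i+1})&\ge\ell_i+2\epsilon\bar x-\tfrac12\epsilon^2\tau_i-2K\tau_i^{1/3}\\&\ge\ell_i+\tfrac12\tau_i^{0.4}-2K\tau_i^{1/3}.\end{aligned}$$
By (5), for large $N$ this exceeds $D^{\mathbb Z}(u_i;u_{i+1})+6K$. Since $D^{\mathsf F}\ge D^{\mathbb Z}$, inequality (8) fails for $(S',S)=(\mathsf F,\mathbb Z)$ and $g=D^{\mathsf F}(u_i;\cdot)$. Proposition 5 therefore gives
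$$D^{\mathsf F}(u_i;u_{i+1})=D^{\mathbb Z}(u_i;u_{i+1})\le\ell_i+K\tau_i^{1/3}.$$
The triangle inequality and (9) finish the proof. ∎

**Lemma 7.** *Let $\theta\in[0,1)$. Let $H$ be a height process on $[0,\infty)$ with $H_0(0)=0$, which changes at a position only when a clock there rings. Suppose that:*

- *$H(v)-H(u)\le D^{\mathsf F}(u;v)$ for all $u,v$;*
- *for each $t$, the increments of $H_t$ are i.i.d. with mean $\theta$, and $\mathbb EH_t(0)=j(\theta)t$.*

*Put $X_t=H_t(0)-j(\theta)t$. Then $(N^{-1/2}X_{\lfloor Nr\rfloor})_{0\le r\le2\tau_*}$ converges in law, in the uniform topology, to a Brownian motion of variance $\theta(1-\theta^2)$ per unit time.*

*Proof.* Let $M_t(y)=H_t(y)-H_t(0)-\theta y$, a centred random walk in $y$. For $s\le t$ put $y_{s,t}=\lfloor\theta(t-s)\rfloor$ and
$$\Delta_{s,t}=X_s-X_t-M_t(y_{s,t})=H_s(0)+\theta y_{s,t}+j(\theta)(t-s)-H_t(y_{s,t}).$$
By Lemma 6 and (4), w.o.p.
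$$\Delta_{s,t}\ge-2N^{0.45}\quad\text{for all }s\le t.\tag{10}$$
Also $\mathbb E\Delta_{s,t}=0$, and $\mathbb E\Delta_{s,t}^2=O(N^2)$ by counting rings. Hence
$$\mathbb E|\Delta_{s,t}|=2\,\mathbb E(\Delta_{s,t})_-=O(N^{0.45}).$$
The maximum of $|\Delta_{s',T}|$ over the multiples $s'$ of $\lfloor N^{0.98}\rfloor$ therefore has expectation $O(N^{0.47})$.

By Hoeffding's inequality, w.o.p. $|M_t(y)-M_t(y')|\le K|y-y'|^{1/2}$ for all $t,y,y'$. For general $s$, let $s'\le s$ be the preceding multiple. Then by (10),
$$\Delta_{s,T}-\Delta_{s',T}=-\Delta_{s',s}-M_s(y_{s',s})-M_T(y_{s,T})+M_T(y_{s',T})\le2N^{0.45}+2KN^{0.49}.$$
Together with (10), this gives $\max_s|\Delta_{s,T}|=o_P(\sqrt N)$. Since $X_0=0$, we get, uniformly in $s$,
$$X_s=M_T(y_{s,T})-M_T(y_{0,T})+o_P(\sqrt N).$$
The main term is a centred random walk after $\theta s+O(1)$ steps, each of variance $1-\theta^2$. Donsker's theorem applies. ∎

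### Stationary boundary currents

It is standard that the Bernoulli$(\rho)$ product measure is stationary for $\mathsf L$ when
$$\alpha(1-\rho)-\gamma\rho=(1-q)\rho(1-\rho);$$
see [He, §1.2]. Take $\rho=(1-\theta_L)/2$. If $a\ge1$, this equation holds. If $a<1$, it holds once we thin the boundary up-clock so as to replace $\alpha$ by $\gamma+(1-q)/2<\alpha$.

Let $H^L$ be the resulting stationary height process, with $H^L_0(0)=0$. Set
$$W^L_t=H^L_t(0),\qquad X^L_t=W^L_t-j(\theta_L)t.$$
Thinning only lowers heights, so (1) gives
$$H^L(v)-H^L(u)\le D^{\mathsf L}(u;v).\tag{11}$$
The mean growth rate of $W^L$ is $2\rho(1-\rho)=j(\theta_L)$. So Lemma 7 applies to $H^L$ with $\theta=\theta_L$. If $\theta_R<1$, define $W^R$ and $X^R$ at the right boundary by reflection.

**Lemma 8.** *For deterministic $s\le t$, possibly depending on $N$,*
$$D^{\mathsf L}((0,s);(0,t))=W^L_t-W^L_s+o_P(\sqrt N).$$
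*If $\theta_R<1$, the mirror statement holds for $D^{\mathsf R}$ and $W^R$, and the rescaled processes $X^L,X^R$ converge jointly to independent Brownian motions.*

*Proof.* The lower bound is (11). By stationarity we may take $s=0$. If $\theta_L=0$, then $W^L_t=t/2+o_P(\sqrt N)$ by Lemma 7, and Lemma 6 gives the upper bound.

Let $\theta_L>0$, so that $H^L$ is an $\mathsf L$-solution. Let $g$ be the $\mathbb Z$-solution with $g_0(x)=H_0^L(x)$ for $x\ge0$ and $g_0(x)=|x|$ for $x<0$. We can couple $g_0$ with a two-sided simple symmetric random walk $G_0\le g_0$ with $G_0(0)=0$.

The $\mathbb Z$-solution $G$ is stationary with density $1/2$. By (1) and (2), its restriction to $[0,\infty)$ satisfies the hypotheses of Lemma 7 with $\theta=0$. Thus, uniformly in $r$,
$$g_r(0)\ge G_r(0)=r/2+o_P(\sqrt N).$$
By Proposition 5 with $(S',S)=(\mathbb Z,\mathsf L)$, w.o.p. there is $r\le t$ with
$$W^L_t\ge g_r(0)+D^{\mathsf L}((0,r);(0,t))-6K.$$
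Lemma 6 gives $D^{\mathsf L}(o;(0,r))\le r/2+N^{0.45}$. The triangle inequality now yields $D^{\mathsf L}(o;(0,t))\le W^L_t+o_P(\sqrt N)$.

For independence, partition $[0,T]$ into boundedly many intervals of length at most $\epsilon_0N$. By the first part and (P2), the increments of $W^L$ over these intervals agree up to $o_P(\sqrt N)$ with functions of the clocks in $[0,N/3]$. The same holds for $W^R$ and $[2N/3,N]$. So the limiting finite-dimensional distributions are independent. Tightness comes from Lemma 7. ∎

**Proof of Theorem 2.** The statement does not involve the right boundary, so take $\beta=0$. Lemma 8 gives $2\mathcal J_N=j(\theta_L)N+X^L_N+o_P(\sqrt N)$, where $\theta_L=1-2\rho$. Lemma 7 then proves the claim along integer times. The change of $\mathcal J$ during a unit time interval is bounded by a Poisson variable, so the claim holds for real times too. ∎

## 5. The height near the left end

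In this section $\theta_L<\theta_R<1$. Write
$$\theta=\theta_R,\qquad j=j(\theta_R),\qquad \nu=j(\theta_L)-j=\tfrac12(\theta_R^2-\theta_L^2)>0,\qquad t_0=\lfloor N/\theta\rfloor .$$
The two competing costs are
$$A_t=W^L_t,\qquad B_t=2\theta N+jt+X^R_{t-t_0}-X^R_{t_0}.$$

**Proposition 9.** *Let $t\in[3t_0,T]$ and $0\le y=O(\sqrt N)$ be deterministic. Then*
$$h_t(0)\le A_t+o_P(\sqrt N),\tag{12}$$
$$h_t(y)\le B_t-\theta y+o_P(\sqrt N),\tag{13}$$
$$h_t(y)\ge\min(A_t,\,B_t-y)-o_P(\sqrt N).\tag{14}$$

*Proof of (12) and (13).* For (12), cut $[0,t]$ into boundedly many intervals of length at most $\epsilon_0N$. Then apply the triangle inequality, (P2) and Lemma 8. The same argument at the right boundary gives
$$D((N,t_0);(N,t-t_0))\le j(t-2t_0)+X^R_{t-t_0}-X^R_{t_0}+o_P(\sqrt N).$$

Next take the straight segments from $o$ to $(N,t_0)$ and from $(N,t-t_0)$ to $(y,t)$. Cut each into boundedly many pieces with integer endpoints and nearly equal durations of at most $\epsilon_0N$. On each piece, (P2) identifies $D$ with $D^{\mathsf L}$ or $D^{\mathsf R}$. By (2), (4), Lemma 6 and its mirror version, w.o.p.
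$$D(o;(N,t_0))\le\theta N+jt_0+O(N^{0.45}),$$
$$D((N,t-t_0);(y,t))\le\theta(N-y)+jt_0+O(N^{0.45}).$$
Adding the three bounds gives (13).

*Proof of (14).* We bound from below the cost of reaching the right boundary and returning.

**Step 1: one crossing.** Let $Q(\tau)=c_1(N-\theta\tau)^2/N$, where $c_1>0$ is a small constant. Apply (6) with $\vartheta=\pm(\theta+\epsilon)$ and $\epsilon=2c_1(N-\theta\tau)/N$. We have
$$(\theta+\epsilon)N+j(\theta+\epsilon)\tau=\theta N+j\tau+\epsilon(N-\theta\tau)-\tfrac12\epsilon^2\tau.$$
For small $c_1$ and all $\tau\le T$, we have $|\vartheta|\le(1+\theta)/2$, and the last two terms sum to at least $Q(\tau)$. So w.o.p.
$$D^{\mathbb Z}(u;u+(\pm N,\tau))\ge\theta N+j\tau+Q(\tau)-KT^{1/3}.\tag{15}$$

**Step 2: one round trip.** For $0\le s\le t$ define
$$U_s=W_s^L-js=\nu s+X^L_s,\qquad Y(s)=D((0,s);(0,t))-j(t-s),$$
$$\Gamma(s)=\min_{s\le r\le t}\big[D^{\mathsf L}((0,s);(N,r))+D((N,r);(0,t))\big]-j(t-s).$$
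Proposition 5 with $(S',S)=(\mathsf L,\mathsf{LR})$, together with (11), gives w.o.p.
$$Y(s)\ge\min\{U_t-U_s,\ \Gamma(s)-6K\}.\tag{16}$$

Let $r_2$ attain the minimum in $\Gamma(s)$. Apply Proposition 5 three times, with $(S',S)$ equal to $(\mathsf L,\mathbb Z)$, $(\mathsf R,\mathsf{LR})$ and $(\mathsf R,\mathbb Z)$. Its last sentence applies each time. We obtain times $s\le r_1\le r_2\le r_3\le r_4\le t$ with
$$\begin{aligned}
D^{\mathsf L}((0,s);(N,r_2))&\ge D^{\mathsf L}((0,s);(0,r_1))+D^{\mathbb Z}((0,r_1);(N,r_2))-6K,\\
D((N,r_2);(0,t))&\ge D^{\mathsf R}((N,r_2);(0,r_4))+D((0,r_4);(0,t))-6K,\\
D^{\mathsf R}((N,r_2);(0,r_4))&\ge D^{\mathsf R}((N,r_2);(N,r_3))+D^{\mathbb Z}((N,r_3);(0,r_4))-6K.
\end{aligned}$$
Now use (11), its mirror version, and (15). W.o.p., for every $s$ there are such times with
$$\Gamma(s)\ge2\theta N-N^{0.4}+U_{r_1}-U_s+Q(r_2-r_1)+X^R_{r_3}-X^R_{r_2}+Q(r_4-r_3)+Y(r_4).\tag{17}$$

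**Step 3: excluding further round trips.** By Lemma 7, with probability tending to one, $|X^L|$ and $|X^R|$ are at most $N^{0.6}$ on $[0,T]$. Work on this event, and let $Y_*=\min_sY(s)$.

For large $N$, (17) gives $\Gamma(s)-6K\ge\theta N+Y_*$ for all $s$. Then (16) gives $Y_*\ge\min\{-2N^{0.6},\theta N+Y_*\}$, which forces $Y_*\ge-2N^{0.6}$. Using (16) once more,
$$Y(s)\ge\min\{U_t-U_s,\ \theta N/2\}\quad\text{for all }s.$$

**Step 4: optimizing.** Insert the last bound into (17) with $s=0$. This gives $\Gamma(0)\ge2\theta N-N^{0.4}+\min\Psi$, where the minimum is over $0\le r_1\le\dots\le r_4\le t$ and
$$\Psi=U_{r_1}+Q(r_2-r_1)+X^R_{r_3}-X^R_{r_2}+Q(r_4-r_3)+\min\{U_t-U_{r_4},\theta N/2\}.$$
At $(0,t_0,t-t_0,t)$ we have $\Psi\le3N^{0.6}$. So any minimizer satisfies
$$\nu r_1+Q(r_2-r_1)+Q(r_4-r_3)+\min\{\nu(t-r_4),\theta N/2\}=O(N^{0.6}).$$
It therefore lies within $O(N^{0.8})$ of $(0,t_0,t-t_0,t)$.

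By Lemma 7, the largest oscillation of $X^L$ or $X^R$ over an interval of length $O(N^{0.8})$ is $o_P(\sqrt N)$. The drift terms and $Q$ are nonnegative, so $\min\Psi\ge X^R_{t-t_0}-X^R_{t_0}-o_P(\sqrt N)$. That is,
$$\Gamma(0)+jt\ge B_t-o_P(\sqrt N).\tag{18}$$

**Step 5: conclusion.** Apply Proposition 5 with $(S',S)=(\mathsf L,\mathsf{LR})$ from $o$ to $v=(y,t)$. In the first alternative, (11) gives
$$h_t(y)=D^{\mathsf L}(o;v)\ge H^L_t(y)=A_t+\theta_Ly+o_P(\sqrt N).$$
In the second, the Lipschitz property gives $h_t(y)\ge\Gamma(0)+jt-y-6K$, and (18) applies. Either way (14) holds. ∎

## 6. Proof of Theorem 1

Since $\bar d$ is nonincreasing, it suffices to treat integer times within $O(1)$ of the stated ones.

### The case $\beta>0$

Here $\theta_R<1$, and we use the notation of Section 5. Let $t=\tau_*N+c\omega\sqrt N+O(1)$. Then $t\in[3t_0,T]$ for large $N$. We have $\nu\tau_*=2\theta$ and $\nu\omega=\sqrt V$, so
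$$A_t-B_t=c\sqrt{VN}+X^L_t-(X^R_{t-t_0}-X^R_{t_0})+O(1).$$
By Lemmas 7 and 8,
$$\frac{A_t-B_t}{\sqrt{VN}}\ \Longrightarrow\ \mathcal N(c,1).\tag{19}$$

*Upper bound.* By (11) and (13),
$$D^{\mathsf L}(o;(0,t))-h_t(0)\ge A_t-B_t-o_P(\sqrt N).$$
Proposition 4 with $k=K$, together with (19), gives $\limsup\bar d(t)\le\Phi(-c)$. At time $T$ we have $(A_T-B_T)/N\to2\theta$ in probability, so the same argument gives $\bar d(T)\to0$.

*Lower bound.* Fix $\epsilon>0$, let $m=\lfloor\epsilon\sqrt N\rfloor$, and set
$$E=\Big\{\eta:\ \sum_{x=1}^m(1-2\eta(x))\le-\theta m/2\Big\}.$$
For the chain started empty, the sum at time $s$ equals $h_s(m)-h_s(0)$.

At time $T$, use (13) with $y=m$ and (14) with $y=0$. They give
$$h_T(m)-h_T(0)\le-\theta m+o_P(\sqrt N).$$
Thus $\mathbb P(\eta_T\in E)\to1$. Since $\bar d(T)\to0$, also $\mu_N(E)\to1$.

At time $t$, use (12), and (14) with $y=m$. On the event $\{A_t\le B_t-m\}$ they give $h_t(m)-h_t(0)\ge-o_P(\sqrt N)$. Consequently
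$$\bar d(t)\ge\mu_N(E)-\mathbb P(\eta_t\in E)\ge\mathbb P(A_t\le B_t-m)-o(1)\longrightarrow\Phi\big(-c-\epsilon/\sqrt V\big).$$
Letting $\epsilon\downarrow0$ proves (a) for $\beta>0$.

### The case $\beta=0$

We claim that w.o.p., for all $v=(y,t)$ with $0\le y\le N$,
$$0\le\min\{D^{\mathsf L}(o;v),\,2N-y\}-h(v)\le12K.\tag{20}$$

There are no up-moves at $N$, so by (3), $h_t(N)\le N\le D^{\mathsf L}(o;(N,t))$ at all real times. The systems $\mathsf{LR}$ and $\mathsf L$ make the same moves on $[0,N-1]$. Monotonicity and the Lipschitz property give the first inequality in (20).

For the second, let $m_z=\min_{s\le t}D((z,s);v)$ for $z\in\{0,N\}$. The full configuration is frozen in $\mathsf R$, so $D^{\mathsf R}((N,s);(x,r))=N-x$. Apply Proposition 5 with $S=\mathsf{LR}$ and $S'=\mathsf L$ or $\mathsf R$, and use (3):
$$m_0\ge\min\{y,\ N+m_N-6K\},\qquad m_N\ge\min\{N-y,\ N+m_0-6K\}.$$
Substituting the first bound into the second shows that $m_N\ge N-y-6K$ for large $N$. Proposition 5 with $S'=\mathsf L$ also gives
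$$h(v)\ge\min\{D^{\mathsf L}(o;v),\ N+m_N-6K\}.$$
This proves (20).

The chain started empty has $\frac12(N+h_t(N)-h_t(0))$ vacant sites. By (20), this number is w.o.p. within $6K$ of $(N-\mathcal J_t)_+$. Also $h_t(0)\le2N$, so Proposition 4 gives
$$\bar d(t)\le\mathbb P(\mathcal J_t<N+K)+o(1).$$

By (11), $2\mathcal J_T\ge W^L_T$, and $W^L_T/N\to4$ in probability. So $\bar d(T)\to0$, and $\mu_N$ gives probability $1-o(1)$ to configurations with at most $6K$ vacant sites. Hence, for $t\le T$,
$$\mathbb P(\mathcal J_t<N-12K)-o(1)\le\bar d(t)\le\mathbb P(\mathcal J_t<N+K)+o(1).\tag{21}$$

If $\theta_L>0$, take $t=\tau_*N+c\omega\sqrt N+O(1)$. Theorem 2 shows that $2(\mathcal J_t-N)/\sqrt{VN}$ converges in law to $\mathcal N(c,1)$. Both sides of (21) then tend to $1-\Phi(c)$, which completes (a).

If $\theta_L=0$, take $t=4N+2^{4/3}cN^{1/3}+O(1)$. Then
$$N+O(K)=t/4-2^{-4/3}t^{1/3}(c+o(1)).$$
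Part (b) follows from (21), Theorem B and the continuity of the Tracy–Widom distribution functions. ∎
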